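\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dz}[1]{\|#1\|_{\Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On the rigidity and the growth of pseudo-rotations of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pseudo-rotation is an area- and orientation-preserving diffeomorphism of the closed disc with a single periodic point. We prove that every smooth pseudo-rotation that is $C^k$-close to a rotation is $C^\infty$-rigid, where neither $k$ nor the required closeness depends on the rotation number. This answers a question stated by Fayad and Krikorian for analytic maps. The proof has two parts. A Neishtadt-type averaging replaces a nearly resonant power of the map by an integrable flow, with an exponentially small error. The absence of periodic orbits then forces this flow to be almost isochronous.

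We also obtain results with no closeness assumption. The iterates of a smooth pseudo-rotation either grow at least like a fixed power of the time in the $C^k$ norm, or grow more slowly than every power in every $C^r$ norm. The second case is equivalent to $C^\infty$-rigidity, and it always occurs for non-Brjuno rotation numbers. An analytic map in that case has polylogarithmic growth, and it is analytically conjugate to a rotation on the whole disc under an arithmetic condition weaker than the Diophantine one.
\end{abstract}

\section{Introduction}

The study of pseudo-rotations goes back to Birkhoff. Let $\D$ be the closed unit disc, and let $R_t$ be the rotation of angle $2\pi t$. A pseudo-rotation is an area- and orientation-preserving diffeomorphism $f$ of $\D$ that fixes the origin and has no other periodic point. Its rotation number $\alpha$ is the one of $f|_{\partial\D}$, so it is irrational. We denote by $q_n$ the denominators of the convergents of $\alpha$. A survey can be found in~\cite[\S3]{FK18}.

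Such a map need not be conjugate to $R_\alpha$. Anosov and Katok~\cite{AK} built smooth ergodic examples, Fayad and Saprykina~\cite{FS} built weakly mixing ones for every Liouville $\alpha$, and Berger~\cite{Berger} built transitive analytic ones. A weaker property that $f$ may share with $R_\alpha$ is rigidity. We say that $f$ is \emph{$C^r$-rigid} if some sequence of positive iterates of $f$ converges to the identity in the $C^r$ topology. Rigid maps are not mixing.

Bramham~\cite{BramhamRigid} proved $C^0$-rigidity for sufficiently Liouville rotation numbers. Avila, Fayad, Le Calvez, Xu, and Zhang~\cite{AFLXZ} proved that a $C^r$ pseudo-rotation, $r\ge2$, is $C^{r-1}$-rigid whenever $\alpha$ is not a Brjuno number; that is, whenever $\sum_n q_n^{-1}\log q_{n+1}=\infty$. For Brjuno numbers the available results come from KAM theory~\cite{Russmann,FK09}, and they are local. In particular, \cite[Corollary~A]{AFLXZ} states that an analytic pseudo-rotation is $C^\infty$-rigid if it is $\eps$-close to $R_\alpha$ on a complex $\delta$-neighbourhood of $\D$, where $\eps=\eps(\delta,\alpha)$.

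Fayad and Krikorian~\cite[Question~14]{FK18} asked whether $\eps$ can be chosen independently of $\alpha$. KAM thresholds are of no help here, since they degenerate when $\alpha$ approaches a rational number. Non-rigid pseudo-rotations of regularity below $C^2$ have recently been constructed~\cite{LWY,WY}, but these examples leave the question untouched.

We answer it in the affirmative, and we do not need analyticity. There is an absolute integer $k$ such that, if a $C^\infty$ pseudo-rotation lies in a fixed $C^k$-neighbourhood of the group of rotations, then
\begin{equation}\label{eq:IntroRigid}
f^{q_n}\longrightarrow\Id\quad\mbox{in the $C^\infty$ topology}.
\end{equation}
The limit is taken along the full sequence of denominators. The precise statements are Theorems~\ref{thm:SmoothRigid} and~\ref{thm:AnalyticRigid}.

The same survey asks whether the derivatives of the iterates of a pseudo-rotation admit a polynomial bound~\cite[Question~15]{FK18}. We deduce~\eqref{eq:IntroRigid} from a stronger estimate, namely
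\begin{equation}\label{eq:IntroSlow}
\|f^m\|_{C^r}=O(m^\kappa)\qquad\mbox{for all $r\ge1$ and all $\kappa>0$}.
\end{equation}
Far from the rotations we find a gap. Either~\eqref{eq:IntroSlow} holds, or $\max_{j\le m}\|f^j\|_{C^k}$ eventually exceeds a fixed power of $m$. Moreover, \eqref{eq:IntroSlow} is equivalent to $C^\infty$-rigidity, so it holds for every smooth pseudo-rotation with a non-Brjuno rotation number. See Theorem~\ref{thm:Dichotomy} and Corollary~\ref{cor:Arithmetic}. Gaps of another kind, which separate exponential growth from slower growth, were found in~\cite{PS} and~\cite{AFLXZ}.

If $f$ is analytic, then~\eqref{eq:IntroSlow} improves to
\begin{equation}\label{eq:IntroLog}
\|f^m\|_{C^r}=O\big((\log m)^{Cr}\big),
\end{equation}
with an absolute constant $C$; see Theorem~\ref{thm:Polylog}. If, in addition, $\log q_{n+1}\le q_n^{c_0}$ for all large $n$, where $c_0>0$ is a small absolute constant, then $f$ is analytically conjugate to $R_\alpha$ on the whole of $\D$; see Theorem~\ref{thm:Linearization}. This condition holds for all Diophantine numbers and for some Liouville numbers. It solves the analytic case of the Birkhoff--Herman conjugacy problem~\cite[Question~6]{FK18} in a neighbourhood of the rotations that is independent of $\alpha$.

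The closest earlier result that we know of is due to Avila and Krikorian, and is announced in~\cite[\S3.1]{FK18}. It states that smooth pseudo-rotations in a fixed $C^k$-neighbourhood of the identity are almost reducible, are limits of conjugates of $R_\alpha$, and are smoothly conjugate to $R_\alpha$ when $\alpha$ is Diophantine. According to that survey, their proof combines renormalization with the displacement estimate of~\cite{AFLXZ}, which we also use. We recover their conclusions without relying on them, and we claim no priority for those conclusions. Our contributions are~\eqref{eq:IntroRigid}, \eqref{eq:IntroSlow}, \eqref{eq:IntroLog}, the growth gap, and the analytic conjugacy. We do not decide here whether all smooth or analytic pseudo-rotations are rigid.

Our method comes from the work of Mart\'{\i}n, Ram\'{\i}rez-Ros, and Tamarit-Sariol~\cite{MRT} on the length spectrum of analytic billiards. Following Neishtadt~\cite{Neishtadt}, they write a resonant power of a twist map as an integrable map plus an exponentially small remainder. They then locate the periodic orbits on Birkhoff's radially displaced curves~\cite{Birkhoff}. We use this scheme in the opposite direction. We take a power $f^q$ close to the identity and approximate it by an integrable flow, about which nothing is known at first. Any appreciable twist of this flow would produce a Birkhoff curve, and hence a periodic orbit of $f$. So the flow is almost isochronous, and this gives polynomial bounds for its action-angle variables. These variables reduce $f$ to $R_\alpha$ up to an error so small that the iterates are controlled for a time much longer than $q$. The argument can then be repeated with a larger $q$, whatever the arithmetic of $\alpha$.

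Section~\ref{sec:Main} contains the two general theorems. They are applied to smooth maps in Section~\ref{sec:Smooth} and to analytic maps in Section~\ref{sec:Analytic}. Their proofs occupy Sections~\ref{sec:ProofRemainder} and~\ref{sec:ProofGrowth}.

\section{Main theorems}\label{sec:Main}

\subsection{Dynamics close to a resonance}

From now on, pseudo-rotations are of class $C^\infty$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. Constants that also depend on an order of differentiation $r$ are written $C_r$. We write $\dz{t}$ for the distance from $t$ to $\Z$, and $\|u\|_r=\max_{j\le r}\sup_\D\|D^ju\|$. We set
\[
D_s=\{z\in\C^2:\operatorname{dist}(z,\D)<s\},\qquad |u|_s=\sup_{D_s}|u|.
\]
The domains $D_s$ are convex and invariant under the rotations. A holomorphic map is called real when it is real at real points.

\begin{defi}
Let $M\ge2$. A map $u$ defined on $\D$ is \emph{$M$-tame} when it extends holomorphically to $D_{1/M}$ with $|u|_{1/M}\le M$. An \emph{$M$-tame conjugacy} is an area- and orientation-preserving diffeomorphism $H$ of $\D$ such that $H(0)=0$ and both $H$ and $H^{-1}$ are $M$-tame.
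\end{defi}

Tameness can be checked on the complex ball of radius $1/M$ around each point of $\D$, because the local extensions agree on overlaps. By the Cauchy estimates, first derivatives, products, and compositions of $M$-tame maps are $M^C$-tame. So are reciprocals, square roots, inverses, and implicit functions, provided that the relevant function or Jacobian is at least $1/M$ in modulus on the real domain.

\begin{defi}
A pseudo-rotation $f$ with rotation number $\alpha$ is \emph{$(M,\eps)$-reducible} when there is an $M$-tame conjugacy $H$ such that $\|H^{-1}fH-R_\alpha\|_0\le\eps$.
\end{defi}

There is always a point $z\in\partial\D$ with $f(z)=R_\alpha z$. Therefore
\begin{equation}\label{eq:Boundary}
4\dz{\alpha}\le\|f-\Id\|_0,\qquad \|f-R_\alpha\|_0\le2\|f-R_t\|_0\quad\mbox{for all $t\in\R$}.
\end{equation}
The first inequality has the following converse, proved in~\cite{AFLXZ}.

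\begin{lem}[Displacement estimate]\label{lem:Displacement}
A pseudo-rotation $f$ with rotation number $\alpha$ satisfies $\|f-\Id\|_0\le C\|Df\|_0\,\dz{\alpha}^{1/2}$.
\end{lem}

We transfer such bounds to stronger norms in two ways. For smooth maps we use the interpolation and composition inequalities~\cite[Appendix~A]{Hormander}
\begin{equation}\label{eq:Interpolation}
\|u\|_j\le C_r\|u\|_i^{\frac{r-j}{r-i}}\|u\|_r^{\frac{j-i}{r-i}},\qquad
\|u\circ v\|_r\le C_r\big(\|u\|_r\|v\|_1^r+\|u\|_1\|v\|_r\big),
\end{equation}
where $i\le j\le r$, $i<r$, and $v$ is a diffeomorphism of $\D$. For holomorphic maps we use the next lemma.

\begin{lem}\label{lem:TwoConstants}
Let $0<s\le1$ and $0<\tau\le1/e$. If $u$ is holomorphic on $D_s$, $|u|_s\le1$, and $\|u\|_0\le\tau$, then
\[
|u|_{cs}\le\tau^{3/4},\qquad |u|_{cs/\log^2\tau}\le e\tau.
\]
\end{lem}

\begin{proof}
For each $z\in\D$ there are two vectors $v_1,v_2$ of length $s/4$, at an angle $\pi/3$, such that $z+[0,1]v_1+[0,1]v_2\subset\D$. In the domain $\{|t|<2\}\setminus[0,1]$, the harmonic measure of the slit at $t$ is at least $1-C\sqrt{|t|}$. We apply the two-constants theorem to $u(z+t_1v_1+t_2v_2)$, one variable at a time, and obtain $|u|_{\sigma s}\le\tau^{1-C\sqrt\sigma}$ for small $\sigma>0$. Both bounds follow.
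\end{proof}

Our first theorem says that a moderate bound on one nearly resonant power of a pseudo-rotation produces a very accurate conjugacy.

\begin{thm}\label{thm:Remainder}
There is an absolute constant $\kappa_*>0$ with the following properties. Let $g$ be a pseudo-rotation with rotation number $\alpha$. Let $q\ge1$ be an integer such that $b:=\dz{q\alpha}\le1/q$.
\begin{enumerate}
\item[(i)] Suppose that $b$ is smaller than an absolute constant, and that $g$ and $g^q$ are $M$-tame with $M\le b^{-\kappa_*}$. Then $g$ is $\big((M|\log b|)^C,\exp(-b^{-c})\big)$-reducible.
\item[(ii)] Let $0<\kappa\le\kappa_*$ and $J\ge1$. There exist $r\ge2$ and $b_*>0$, depending only on $\kappa$ and $J$, such that $g$ is $(b^{-C\kappa},b^J)$-reducible whenever $b\le b_*$ and
\[
\|g\|_1,\ \|g^q\|_1\le b^{-\kappa},\qquad \|g\|_r,\ \|g^q\|_r\le b^{-1-\kappa r}.
\]
\end{enumerate}
\end{thm}

We prove it in Section~\ref{sec:ProofRemainder}. It is essential that the constant $C$ in~(ii) does not depend on $J$.

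\subsection{Growth of the iterates}

\begin{defi}
A pseudo-rotation $f$ is \emph{slow} when $\|f^m\|_r=O(m^\kappa)$ as $m\to+\infty$, for all $r\ge1$ and $\kappa>0$.
\end{defi}

If a positive power of $f$ is slow, then so is $f$. Repeated use of Theorem~\ref{thm:Remainder} gives the following criteria.

\begin{thm}\label{thm:Growth}
There exist an absolute integer $k$ and a positive function $\eps_*(K)$ with the following property. Let $f$ be a pseudo-rotation that satisfies one of these conditions:
\begin{enumerate}
\item[(a)] $\|f\|_k\le K$ and $\|f-R_t\|_0\le\eps_*(K)$ for some $K\ge1$ and $t\in\R$; or
\item[(b)] $\max_{1\le j\le m}\|f^j\|_k\le m^{\kappa_*}$ for infinitely many $m$.
\end{enumerate}
Then $f$ is slow. Moreover, for each $\kappa>0$ there are arbitrarily small numbers $\eps>0$ for which $f$ is $(\eps^{-\kappa},\eps)$-reducible.
\end{thm}

We prove it in Section~\ref{sec:ProofGrowth}.

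\begin{remark}\label{rem:Slow}
Slow pseudo-rotations satisfy~(b). Hence the last assertion of the theorem holds for all of them.
\end{remark}

\section{On the rigidity of smooth pseudo-rotations}\label{sec:Smooth}

\subsection{Study close to the rotations}

We first record the consequences of slow growth.

\begin{pro}\label{pro:Slow}
Let $f$ be a slow pseudo-rotation.
\begin{enumerate}
\item[(i)] For all $r\ge1$ and $\kappa>0$, we have $\|f^m-\Id\|_r=O\big(m^\kappa\dz{m\alpha}^{1/4}\big)$. In particular, $f^{q_n}\to\Id$ in the $C^\infty$ topology.
\item[(ii)] There are analytic area-preserving diffeomorphisms $H_n$ of $\D$ such that $H_n^{-1}fH_n\to R_\alpha$ and $H_nR_\alpha H_n^{-1}\to f$ in the $C^\infty$ topology.
\end{enumerate}
\end{pro}

\begin{proof}
For~(i), apply Lemma~\ref{lem:Displacement} to $f^m$, interpolate between $C^0$ and $C^{2r}$, and recall that $\dz{q_n\alpha}<1/q_n$.

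For~(ii), Remark~\ref{rem:Slow} gives $M_n\to\infty$ and $M_n$-tame conjugacies $H_n$ with $\|H_n^{-1}fH_n-R_\alpha\|_0\le M_n^{-n}$. The differences $H_n^{-1}fH_n-R_\alpha$ and $f-H_nR_\alpha H_n^{-1}$ are $O(M_n^{C-n})$ in $C^0$ and $O(M_n^{Cr})$ in $C^{2r}$. By interpolation, they tend to zero in $C^r$.
\end{proof}

Theorem~\ref{thm:Growth} and Proposition~\ref{pro:Slow} give the rigidity theorem announced in the introduction.

\begin{thm}\label{thm:SmoothRigid}
There are absolute constants $k$ and $\eps>0$ with the following property. Every pseudo-rotation $f$ such that $\|f-R_t\|_k\le\eps$ for some $t\in\R$ is slow, and $f^{q_n}\to\Id$ in the $C^\infty$ topology.
\end{thm}

\subsection{Study far from the rotations}

\begin{thm}\label{thm:Dichotomy}
Let $k$ be as in Theorem~\ref{thm:Growth}. The following properties of a pseudo-rotation $f$ are equivalent: $f$ is slow; $f$ is $C^\infty$-rigid; $f$ is $C^k$-rigid. If they fail, then
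\[
\max_{1\le j\le m}\|f^j\|_k>m^{\kappa_*}\qquad\mbox{for all large $m$}.
\]
\end{thm}

\begin{proof}
Slow maps are $C^\infty$-rigid by Proposition~\ref{pro:Slow}. If $f$ is $C^k$-rigid, then some positive power of $f$ satisfies condition~(a) of Theorem~\ref{thm:Growth}, so $f$ is slow. If $f$ is not slow, then condition~(b) fails.
\end{proof}

\begin{cor}\label{cor:Arithmetic}
Let $f$ be a pseudo-rotation with rotation number $\alpha$.
\begin{enumerate}
\item[(i)] If $\alpha$ is not a Brjuno number, then $f$ is slow.
\item[(ii)] If $\alpha$ is Liouville and $\|Df^m\|_0$ is bounded by a polynomial in $m$, then $f$ is slow.
\item[(iii)] If $\alpha$ is Diophantine, then $f$ is $C^k$-rigid if and only if it is smoothly conjugate to $R_\alpha$.
\item[(iv)] For each $K\ge1$ there is an open set $\mathcal A_K\subset\R$, containing all the rational numbers, such that $f$ is slow whenever $\|f\|_k\le K$ and $\alpha\in\mathcal A_K$.
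\end{enumerate}
\end{cor}

\begin{proof}
In case~(i), $f$ is $C^k$-rigid by the theorem of~\cite{AFLXZ} quoted in the introduction.

In case~(ii), the chain rule and an induction on $r$ show that $\|f^m\|_r$ is polynomially bounded for each $r$. Take integers $m\to\infty$ along which $\dz{m\alpha}$ decays faster than every power of $m$. Lemma~\ref{lem:Displacement} and interpolation show that $f^m\to\Id$ in $C^k$ along them, as observed in~\cite[\S3.2]{FK18}.

For~(iii) we use Herman's local theorem~\cite{FK09}. It states that, for Diophantine $\alpha$, every pseudo-rotation with rotation number $\alpha$ in some $C^\infty$-neighbourhood of $R_\alpha$ is smoothly conjugate to $R_\alpha$. If $f$ is $C^k$-rigid, then Proposition~\ref{pro:Slow} places a conjugate of $f$ in that neighbourhood. The converse is clear.

For~(iv), fix a rational number $p/q$. The norm $\|f^q\|_k$ is bounded in terms of $K$ and $q$. By Lemma~\ref{lem:Displacement}, $f^q$ satisfies condition~(a) when $\alpha$ is close enough to $p/q$.
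\end{proof}

\begin{remark}
Bramham~\cite{BramhamApprox} showed that every smooth pseudo-rotation is a $C^0$-limit of periodic diffeomorphisms. Replacing $\alpha$ by nearby rationals in Proposition~\ref{pro:Slow}, we see that every slow one is a $C^\infty$-limit of area-preserving periodic diffeomorphisms.
\end{remark}

\section{On the rigidity of analytic pseudo-rotations}\label{sec:Analytic}

\subsection{Rigidity and polylogarithmic growth}

A pseudo-rotation is analytic when it extends holomorphically to some $D_\delta$. Theorem~\ref{thm:SmoothRigid} and the Cauchy estimates answer~\cite[Question~14]{FK18}.

\begin{thm}\label{thm:AnalyticRigid}
For every $\delta>0$ there exists $\eps=\eps(\delta)>0$ such that every analytic pseudo-rotation with $|f-R_t|_\delta\le\eps$ for some $t\in\R$ is slow and $C^\infty$-rigid.
\end{thm}

The next two theorems apply to these maps. The first one also applies to every analytic pseudo-rotation with a non-Brjuno rotation number.

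\begin{thm}\label{thm:Polylog}
Let $f$ be a slow analytic pseudo-rotation.
\begin{enumerate}
\item[(i)] The map $f^m$ is $(\log m)^C$-tame for all large $m$. In particular, \eqref{eq:IntroLog} holds.
\item[(ii)] The map $f$ is $\big((\log q_{n+1})^C,\exp(-q_{n+1}^c)\big)$-reducible for all large $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\kappa>0$ be a small absolute constant. Suppose that $f$ is $M$-tame and $(M,\eps)$-reducible, with $M\le\eps^{-\kappa}$ and $\eps$ small. Remark~\ref{rem:Slow} provides such a pair. Let $g=H^{-1}fH$ be the corresponding conjugate. It is $M^C$-tame, so Lemma~\ref{lem:TwoConstants} gives $|g-R_\alpha|_{2s}\le\eps^{1/2}$ with $s=M^{-C}$. As rotations are isometries,
\begin{equation}\label{eq:ComplexIterates}
|g^i-R_{i\alpha}|_s\le\eps^{1/4},\qquad 0\le i\le\eps^{-1/4}.
\end{equation}
Dirichlet's theorem gives $q\le\eps^{-1/4}$ with $b=\dz{q\alpha}\le\eps^{1/4}$. We note that $M\le b^{-4\kappa}$. Theorem~\ref{thm:Remainder}(i) applies to $g$, and shows that $f$ is $(M',\eps')$-reducible with
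\[
M'=(M|\log b|)^C,\qquad \eps'=\exp(-b^{-c}).
\]
Since $\kappa$ is small, $M'\le\frac14|\log\eps'|$. So the construction can be repeated. It yields sequences $M_j$, $\eps_j$, $g_j$, and $b_j$, where $b_j$ decreases to zero and $M_j\le|\log b_j|$ for $j\ge1$. Hence $M_{j+1}\le|\log b_j|^C$ for $j\ge1$.

At each stage, \eqref{eq:ComplexIterates} and Lemmas~\ref{lem:Displacement} and~\ref{lem:TwoConstants} give $|g^q-\Id|_{cs}\le b^{1/4}$. Thus $|g^{lq}-\Id|_{cs/2}\le b^{1/20}$ for $l\le b^{-1/5}$. Writing $m=lq+i$ with $0\le i<q$, we deduce that $g_j^m$ is $M_j^C$-tame for all $m\le b_j^{-1/5}$. The same then holds for $f^m$. Given a large $m$, choose $j$ with $b_{j-1}^{-1/5}<m\le b_j^{-1/5}$. Then $M_j\le(5\log m)^C$, which proves~(i).

For~(ii), apply Theorem~\ref{thm:Remainder}(i) with $g=f$, $q=q_n$, and $M=(\log q_{n+1})^C$. Here $q_{n+1}<1/b<2q_{n+1}$.
\end{proof}

\subsection{Analytic conjugacy}

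The conjugacies in Theorem~\ref{thm:Polylog} are defined on shrinking complex domains. We use them only to estimate some weighted Birkhoff averages on the real disc. The rapid convergence of such averages along quasi-periodic orbits is well known; see, for instance, \cite{DY}.

\begin{thm}\label{thm:Linearization}
There is an absolute constant $c_0>0$ with the following property. If $f$ is a slow analytic pseudo-rotation and $\log q_{n+1}\le q_n^{c_0}$ for all large $n$, then $f$ is conjugate to $R_\alpha$ by an analytic area-preserving diffeomorphism of $\D$.
\end{thm}

\begin{proof}
Write $R=R_\alpha$. By Theorem~\ref{thm:Polylog}(ii) and Lemma~\ref{lem:TwoConstants}, there are an arbitrarily small $\eps_0$, a number $s\ge1/|\log\eps_0|$, and a $(1/s)$-tame conjugacy $H_0$ such that $g=H_0^{-1}fH_0$ satisfies $|g-R|_{2s}\le\eps_0$. Set $\eps_j=\eps_0^{2^j}$ and $s_j=(1+2^{-j})s$. Starting from $g_0=g$ and $\Phi_0=\Id$, we construct real holomorphic maps such that
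\[
|g_j-R|_{s_j}\le\eps_j,\qquad |\Phi_j-\Id|_{s/2}\le\sum_{i<j}\eps_i^{1/2},\qquad \Phi_j\circ g=g_j\circ\Phi_j\ \mbox{ on $\D$}.
\]

\emph{Step 1: The change of variables.} Let $L=|\log\eps_j|$ and $\sigma=(s_j-s_{j+1})/4\ge1/(8L)$. Let $N=\lfloor\eps_j^{-1/4}\rfloor$, and put
\[
p(x)=\Big(\frac{1+x+\dots+x^{N-1}}{N}\Big)^N=\sum_{m<N^2}p_mx^m,\qquad V=\sum_mp_mR^{-m}g_j^m.
\]
The weights $p_m$ are non-negative and add up to one, so $|V-\Id|_{s_j-\sigma}\le\eps_j^{1/2}$. Hence $g_{j+1}=Vg_jV^{-1}$ is defined on $D_{s_j-2\sigma}$, where $|g_{j+1}-R|\le1$. Let $\Phi_{j+1}=V\circ\Phi_j$. It remains to prove that $|g_{j+1}-R|_{s_{j+1}}\le\eps_j^2$.

\emph{Step 2: The error on the real disc.} On $\D$ we have
\[
\mathcal E:=(g_{j+1}-R)\circ\Phi_{j+1}=\sum_mp_mR^{-m}\big(\Phi_j\circ g^{m+1}-R\,\Phi_j\circ g^m\big).
\]
Choose $n$ with $2q_n\le N<2q_{n+1}$, so that $1/s\le L\le C\log q_{n+1}$. By Theorem~\ref{thm:Polylog}(ii), there is an $M$-tame conjugacy $H$, with $M=(\log q_{n+1})^C$, such that
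\[
\|H^{-1}g^mH-R^m\|_0\le m\exp(-q_{n+1}^c),\qquad m\ge1.
\]
The map $W=\Phi_j\circ H$ is $M^C$-tame. We identify $\R^2$ with $\C$ and expand $W=\sum_lW_l$ in Fourier series along circles, with $W_l\circ R_t=e^{2\pi i(l+1)t}W_l$. Then $\|W_l\|_0\le M^C\exp(-|l|/M^C)$. Setting $x_l=e^{2\pi il\alpha}$, we get
\[
\mathcal E\circ H=e^{2\pi i\alpha}\sum_{l\ne0}(x_l-1)p(x_l)W_l+O\big(N^2M^C\exp(-q_{n+1}^c)\big).
\]
If $0<|l|<q_n$, then $|x_l-1|\ge2/q_n$, and so $|p(x_l)|\le2^{-N}$. For the other indices we use $|p(x_l)|\le1$. If $c_0$ is small, then $M^C\le q_n^{1/2}$. We conclude that $\|\mathcal E\|_0\le\exp(-q_n^c)$.

\emph{Step 3: The error on the complex domain.} Lemma~\ref{lem:TwoConstants} extends this bound to $D_{cs}$, with a smaller exponent. The image of $D_{cs}$ under $\Phi_{j+1}$ contains $D_{cs/2}$, so $|g_{j+1}-R|_{cs/2}\le\exp(-q_n^c)$. We apply the three-circles theorem on complex lines through the points of $\D$, with radii $cs/2$, $s_{j+1}$, and $s_j-2\sigma$. It gives
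\[
|g_{j+1}-R|_{s_{j+1}}\le\exp(-cq_n^c/L).
\]
Since $L\le Cq_n^{c_0}$, this is at most $e^{-2L}=\eps_j^2$ when $c_0$ and $\eps_0$ are small.

\emph{Step 4: The limit.} The maps $\Phi_j$ converge on $D_{s/2}$ to a map $\Phi$ that is $C^1$-close to the identity on $\D$ and satisfies $\Phi\circ g=R\circ\Phi$. The topological disc $\Phi(\D)$ and the image of the area form are invariant under $R$, hence under all rotations. Thus $\Phi(\D)$ is a round disc, and that form has an analytic density $\varrho(|w|^2)$. Composing $\Phi$ with $w\mapsto w\big(\int_0^1\varrho(t|w|^2)\,dt\big)^{1/2}$ gives an area-preserving conjugacy onto $\D$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Remainder}}\label{sec:ProofRemainder}

\subsection{Flows, smoothing, and Fourier components}

We write $v^\perp=R_{1/4}v$. The flow of a vector field $X$ is denoted by $\phi_X^t$, and the Hamiltonian vector field of a function $G$ is $(\nabla G)^\perp$.

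We need the classical analytic smoothing of Moser and Zehnder; see~\cite{Salamon}. It is applied after a linear extension from $\D$ to the plane. For $u\in C^r(\D)$ and $0<s\le1$, it gives a real holomorphic map $S_su$ on $D_s$ such that
\begin{equation}\label{eq:Smoothing}
|S_su|_s\le C_r\|u\|_0,\qquad \|u-S_su\|_1\le C_rs^{r-1}\|u\|_r.
\end{equation}

Given a smooth map $g:\D\to\R^2\simeq\C$ and a small number $b>0$, we define
\[
g_{[l]}(z)=\int_0^1e^{-2\pi i(l+1)t}g(R_tz)\,dt,\qquad \mathcal T_b(g)=\sum_{|l|>1/(2b)}\|g_{[l]}\|_0.
\]
Then $g=\sum_lg_{[l]}$, and $g_{[0]}$ commutes with the rotations. Integration by parts and a shift of the contour give, respectively,
\begin{equation}\label{eq:Tail}
\mathcal T_b(g)\le C_r\|g\|_rb^{r-1}\quad(r\ge2),\qquad
\mathcal T_b(g)\le M^C\exp\big(-1/(bM^C)\big)\quad\mbox{if $g$ is $M$-tame}.
\end{equation}

\subsection{The averaging and the isochrony lemmas}

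The first lemma is the form of Neishtadt's theorem~\cite{Neishtadt} that suits maps close to the identity; see also~\cite{BG}. We include the short proof by discrete averaging, which is due to Gelfreich and Vieiro~\cite{GV}.

\begin{lem}[Averaging lemma]\label{lem:Averaging}
Let $F$ be a real holomorphic map on $D_s$ with $|F-\Id|_s\le\eps\le s/44$. There is a real holomorphic vector field $X$ such that
\[
|X|_{3s/4}\le2\eps,\qquad |\phi_X^1-F|_{s/2}\le s\,e^{-s/(44\eps)}.
\]
\end{lem}

\begin{proof}
Let $n=\lfloor s/(44\eps)\rfloor$ and $\mu_0=s/(4n\eps)\ge11$. For complex $|\mu|\le\mu_0$, the first $n$ iterates of $F_\mu=\Id+\mu(F-\Id)$ are defined on $D_{3s/4}$. Put
\[
\Delta u=u\circ F_\mu-u,\qquad X_\mu=\sum_{j=1}^n\frac{(-1)^{j-1}}{j}\Delta^j\Id.
\]
The map $\Delta^j\Id$ is bounded by $2^{j-1}\mu_0\eps$ and vanishes to order $j$ at $\mu=0$. By the Schwarz lemma, it is bounded by $\eps|\mu|(2|\mu|/\mu_0)^{j-1}$. Therefore $|X_\mu|_{3s/4}\le2\eps|\mu|\le s/8$ for $|\mu|\le\mu_0/4$. For these values of $\mu$ we have $|\phi^1_{X_\mu}-F_\mu|_{s/2}\le s$.

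On formal series in $\mu$, the operator $1+\Delta$ is an algebra automorphism equal to the identity modulo $\mu$. Its logarithm is a derivation. This formal vector field has time-one map $F_\mu$ and agrees with $X_\mu$ up to order $n$. So $\phi^1_{X_\mu}-F_\mu$ vanishes to order $n+1$ at $\mu=0$. As $\mu_0/4>e$, the Schwarz lemma bounds it by $se^{-n-1}$ at $\mu=1$. We take $X=X_1$.
\end{proof}

The second lemma describes the flows that can approximate a pseudo-rotation. It makes no assumption on the critical points of the Hamiltonian away from the origin.

\begin{lem}[Isochrony lemma]\label{lem:Isochrony}
There is an absolute constant $A_1$ with the following property. Let $G$ be a real $K$-tame function, constant on $\partial\D$, whose vector field $Y=(\nabla G)^\perp$ satisfies $Y(0)=0$ and $\|Y\|_0=1$. Let $F$ be a pseudo-rotation such that
\[
\|F-\phi_Y^a\|_1\le\lambda^{A_1},\qquad\mbox{where}\quad 0<\lambda\le a\le K^{-A_1}.
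\]
Then $F$ is $(K^C,K^C\lambda)$-reducible.
\end{lem}

Its proof is given in Subsection~\ref{ssec:Isochrony}. In Subsection~\ref{ssec:Technical} we combine both lemmas to obtain the following statement, which covers the smooth and the analytic cases at once.

\begin{thm}\label{thm:Technical}
There is an absolute constant $A$ with the following property. Let $F$ be a pseudo-rotation with rotation number $\beta$, and let $b=\dz{\beta}$. Let $M\ge2$, and let $\tilde F$ be a real holomorphic map on $D_{1/M}$ such that
\[
|\tilde F-\Id|_{1/M}\le\eps\le(M|\log\eta|)^{-A},\qquad \|F-\tilde F\|_1\le\eta\le b^A
\]
for some $\eps,\eta>0$. Then $F$ is $\big((M|\log b|)^A,\eta^{1/A}\big)$-reducible.
\end{thm}

\subsection{Technical lemmas}

In the next two lemmas, $G$ is a real $K$-tame function, $Y=(\nabla G)^\perp$, and $\phi^t=\phi^t_Y$. They are the usual constructions of action-angle variables, with polynomial bounds.

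\begin{lem}\label{lem:Annulus}
Let $0<\lambda\le1/K$, and let $\gamma\subset\D$ be a closed orbit on which $|Y|\ge\lambda$. Its period lies between $K^{-C}$ and $\lambda^{-C}$. It has an annular neighbourhood in the plane with coordinates $\theta\in\R/\Z$ and $E=G$, $|E-G(\gamma)|\le\lambda^C$, in which the flow is $\dot\theta=1/T(E)$, $\dot E=0$. The coordinate map, its inverse, and the period $T$ extend holomorphically to a distance $\lambda^C$, with derivatives bounded by $\lambda^{-C}$.
\end{lem}

\begin{proof}
The direction of $Y$ turns at a rate at most $\|DY\|_0$ along an orbit, which gives the lower bound for the period. Around each point of $\gamma$ there is a complex ball of radius $\lambda^C$ on which $G$ and one Cartesian coordinate $x$ form a chart, with bounds $\lambda^{-C}$ in both directions. In this chart the level curves are segments, and the time along them is $\pm\int dx/\partial_yG$, where $y$ is the other Cartesian coordinate. By a packing argument, at most $\lambda^{-C}$ such charts are needed to cover $\gamma$. Adding the passage times gives $T(E)$ and the time $t$ measured from a fixed transversal, with the stated bounds. We set $\theta=t/T(E)$. The Jacobian of $(\theta,E)$ is $\pm1/T$, so the inverse function theorem gives the bounds for the inverse map.
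\end{proof}

\begin{lem}\label{lem:ActionAngle}
Suppose that $Y(0)=0$, $D^2G(0)\ge K^{-1}\Id$, and $|Y(z)|\ge|z|/K$ on $\D$. Suppose also that $\D\setminus\{0\}$ is a union of closed orbits surrounding the origin. Then the period $T(z)$ is $K^C$-tame, and there is a $K^C$-tame conjugacy $H$ such that
\[
H^{-1}\phi^tH(z)=R_{t/T(H(z))}\,z.
\]
\end{lem}

\begin{proof}
We may assume that $G(0)=0$. Let $\pi I(z)$ be the area enclosed by the orbit of $z$, so that $\pi\,dI=T\,dG$. For $z\ne0$ we define, in complex notation,
\[
\vartheta(z)=\int_0^1\arg\big(e^{-2\pi it}\phi^{tT(z)}(z)\big)\,dt,\qquad \Psi(z)=\sqrt{I(z)}\,e^{i\vartheta(z)}.
\]
The argument is chosen continuous in $t$. It is periodic in $t$, because the orbits turn once counterclockwise around the origin. Hence $\Psi\circ\phi^t=R_{t/T}\Psi$. It follows that $\Psi$ is a bijection of $\D\setminus\{0\}$ with Jacobian one.

It remains to see that $T$ and $\Psi$ are $K^C$-tame, since we can then take $H=\Psi^{-1}$. The function $G$ increases across the nested orbits. So an orbit through a point with $|z|\ge K^{-C}$ satisfies $|Y|\ge K^{-C'}$, with $C'$ depending only on $C$. At such points, tameness follows from Lemma~\ref{lem:Annulus}.

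Near the origin we work on complex balls of radius $K^{-C}$, and all bounds below are $K^C$. Taylor's formula gives $G(z)=\langle S(z)z,z\rangle$ with $S$ symmetric and positive definite at real points. In the Morse coordinates $\zeta=S(z)^{1/2}z$ we have $G=|\zeta|^2$, and the area form has a tame density $\varrho(\zeta)\ge K^{-C}$. Let $\bar\varrho(\zeta)=\int_0^1\varrho(R_t\zeta)\,dt$. Then $T=\pi\bar\varrho$ is tame. Define
\[
\chi(\zeta)=\int_0^1t\,\Big(\frac{\varrho}{\bar\varrho}-1\Big)(R_t\zeta)\,dt,\qquad
\xi=\Big(\int_0^12t\,\bar\varrho(t\zeta)\,dt\Big)^{1/2}R_{\chi(\zeta)}\zeta.
\]
Since $\dot\zeta=2\zeta^\perp/\varrho$, we find that $|\xi|^2=I$ and $\xi\circ\phi^t=R_{t/T}\xi$. Thus $z\mapsto\xi$ is tame and area-preserving, and its inverse $h$ is tame. In these coordinates,
\[
\Psi=\xi\,e^{i\omega(|\xi|)},\qquad \omega(x)=\int_0^1\arg\frac{h(xe^{2\pi it})}{xe^{2\pi it}}\,dt.
\]
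The vector $h(xe^{2\pi it})/x$ is a tame function of $x$, and its length is at least $K^{-C}$ for small real $x$. So $\omega$ is tame. The substitution $t\mapsto t+1/2$ shows that $\omega$ is even. Hence $\omega(|\xi|)$ is a tame function of $\xi_1^2+\xi_2^2$, and $\Psi$ is tame near the origin.
\end{proof}

The last lemma passes from a power of the map to the map itself.

\begin{lem}\label{lem:Root}
Let $g$ be a pseudo-rotation with rotation number $\alpha$. Suppose that $b=\dz{q\alpha}$ is smaller than an absolute constant, and that $q\le1/b$ and $\|Dg\|_0\le1/b$. If
\[
\|g^q-R_{q\alpha}\|_0\le\tau,\qquad \mathcal T_b(g)\le\tau,\qquad \tau\le b^{40},
\]
then $\|g-R_\alpha\|_0\le\tau^{1/3}$.
\end{lem}

\begin{proof}
Since $g$ commutes with $g^q$, we have $\|gR_{q\alpha}-R_{q\alpha}g\|_0\le2\tau/b$. Taking Fourier components gives $|e^{2\pi ilq\alpha}-1|\,\|g_{[l]}\|_0\le2\tau/b$. The first factor is at least $4b$ when $0<|l|\le1/(2b)$. Therefore $\|g-g_{[0]}\|_0\le\tau':=\tau b^{-3}$.

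The modulus of $g_{[0]}$ takes a constant value $\rho(x)$ on the circle of radius $x$. The image of this circle under $g$ surrounds the origin, encloses an area $\pi x^2$, and lies within $\tau'$ of the circle of radius $\rho(x)$. Thus $|\rho(x)-x|\le\tau'$. For $x=|z|\ge\tau^{1/2}/2$ we can write
\[
g_{[0]}(z)=\rho(x)e^{2\pi i\omega(x)}z/x,\qquad |\omega'(x)|\le C/(bx).
\]
One application of $g$ changes the radius by at most $2\tau'$, and it changes the angle, measured in turns, by $\omega(x)+O(\tau'/x)$. So $g^q$ changes the angle by $q\omega(x)+O\big(q^2\tau'/(bx)\big)$ when $x\ge\tau^{1/2}$. Comparing with $R_{q\alpha}$, we obtain
\[
\dz{q(\omega(x)-\alpha)}\le C\tau^{1/2}b^{-6},\qquad \tau^{1/2}\le x\le1.
\]
On the boundary we can choose the branch of $\omega$ so that $|\omega(1)-\alpha|\le C\tau'$. By continuity, $|\omega(x)-\alpha|\le C\tau^{1/2}b^{-6}$ on the whole interval. Finally, $|g(z)-R_\alpha z|\le3\tau^{1/2}$ for $|z|\le\tau^{1/2}$. The claim follows because $\tau^{1/6}b^{-6}\le b^{2/3}$.
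\end{proof}

\subsection{Proof of Lemma~\ref{lem:Isochrony}}\label{ssec:Isochrony}

Replacing $K$ by a fixed power, we may assume that $K$ is large. We normalize $G(0)=0$. The constant $A_1$ is chosen last, and no other constant depends on it. There are five steps.

\medskip\noindent
\emph{Step 1: The flow has almost no twist.} We claim that
\begin{equation}\label{eq:NoTwist}
|T'(E)|\le\lambda\quad\mbox{on every closed orbit in $\D$ along which $|Y|\ge\lambda$}.
\end{equation}
Suppose that this fails on an orbit $\gamma$. We use the coordinates of Lemma~\ref{lem:Annulus} and put $\nu=1/T$. Let $\rho$ be a large fixed power of $\lambda$. There is an interval of values of $E$ of length $3\rho$, corresponding to orbits just inside $\gamma$, on which $\rho\le|\nu'|\le1/\rho$. On this annulus, a lift of $F$ is $\rho^{20}$-close in $C^1$ to the map $(\theta,E)\mapsto(\theta+a\nu(E),E)$.

Let $n=\lceil\rho^{-4}\rceil$ and $(\theta_n,E_n)=F^n(\theta,E)$, with $E$ in the middle third of the interval. The first $n$ iterates stay in the annulus, and
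\[
|\theta_n-\theta-na\nu(E)|\le2n^2\rho^{19}\le1.
\]
The matrix $DF^n$ is a product of $n$ shears, each perturbed by at most $\rho^{20}$. Any product of at most $n$ of these shears has norm at most $2n/\rho$. Expanding, we see that $DF^n$ differs from the product of the shears by at most
\[
\sum_{l\ge1}\binom nl(2n/\rho)^{l+1}\rho^{20l}\le1.
\]
Since $a\ge\rho$, the derivative $\partial\theta_n/\partial E$ has a constant sign and modulus at least $\rho^{-2}-1$. Besides, $na\nu$ varies by at least $1/\rho>4$ across the middle third. Hence there is an integer $p$ such that the equation $\theta_n=\theta+p$ defines a closed graph $E=\zeta(\theta)$.

The map $F^n$ sends each point $(\theta,\zeta(\theta))$ to a point $(\theta,\hat\zeta(\theta))$ of the annulus. The graphs of $\zeta$ and $\hat\zeta$ bound discs of equal area, so they meet. A common point is periodic for $F$. It is not the origin, because $Y$ does not vanish on the annulus. This contradiction proves~\eqref{eq:NoTwist}.

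\medskip\noindent
\emph{Step 2: An orbit of moderate period.} Since $\|Y\|_0=1$ and $G$ is $K$-tame, the interval $G(\D)$ has length at least $K^{-C}$. Almost every level of $G$ in this interval is a union of closed orbits. By the coarea formula, the integral over all levels of the sum of their periods is at most $\pi$. So there are an absolute constant $C_0$ and a closed orbit $\gamma_0$ in the interior of $\D$ such that
\begin{equation}\label{eq:Gamma0}
T(\gamma_0)\le K^{C_0}-1,\qquad |G(\gamma_0)|\ge K^{-C_0}.
\end{equation}

\medskip\noindent
\emph{Step 3: Slow points on orbits of moderate period.} Let $\mu=K^{-C_1}$, where $C_1$ is a large absolute constant. The constants $C$ in this step do not depend on $C_1$. If $A_1$ is large, then $\lambda\le\mu$ and
\begin{equation}\label{eq:Velocity}
\|(F-\Id)/a-Y\|_0\le\mu^2.
\end{equation}
Let $z$ be a point with $0<|Y(z)|\le\mu$ on a closed orbit of period $T\le K^{C_0}$. We claim that $D^2G(0)$ is definite, with eigenvalues of modulus at least $\mu$, that the orbit surrounds the origin, and that
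\begin{equation}\label{eq:Central}
|G(w)|<K^{-C_0},\qquad |Y(w)|\ge\mu|w|
\end{equation}
for all $w$ on or inside the orbit. We will call such an orbit \emph{central}.

Let $L=DY(z)$ and $d=\mu^{1/10}$. We first show that $|\det L|>d$. Suppose otherwise. The trace of $L$ is zero, so $L^2=-(\det L)\Id$ and $e^{tL}=\Id+tL+O(K^Cd)$ for $0\le t\le T$. Variation of constants then keeps the orbit within $K^C\mu$ of $z$. The velocity $y(t)=Y(\phi_Y^tz)$ solves $\dot y=(L+O(K^C\mu))y$, whence
\[
y(t)=y(0)+tLy(0)+O(K^Cd\,|y(0)|),\qquad 0\le t\le T.
\]
The identity $y(T)=y(0)$ gives $TLy(0)=O(K^Cd\,|y(0)|)$. Thus $|y(t)-y(0)|\le|y(0)|/2$ on $[0,T]$, which contradicts $\int_0^Ty=0$. So $|\det L|>d$, and $\|L^{-1}\|\le K^C/d$.

Next we show that $z$ is at a distance greater than $\mu^{1/2}$ from $\partial\D$. On the boundary we can write $Y(w)=u(w)w^\perp$. Suppose that a boundary point lies within $\mu^{1/2}$ of $z$. At that point, $|u|\le K^C\mu^{1/2}$, while the tangential derivative of $Y$ has length at least $d/K^C$. Hence the tangential derivative of $u$ has modulus at least $d/K^C$. Moving a distance $\mu^{1/4}$ to each side, we find points where $u\ge\mu$ and $u\le-\mu$. By~\eqref{eq:Velocity}, $F$ has a fixed point between them, which is impossible.

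The disc of radius $\mu^{1/2}$ around $z$ is therefore contained in $\D$. On its boundary,
\[
(F(w)-w)/a=L(w-z)+O(K^C\mu),\qquad |L(w-z)|\ge\mu^{3/5}/K^C.
\]
So $F-\Id$ has non-zero degree there, and $F$ has a fixed point in this disc. That point must be the origin. Thus $|z|<\mu^{1/2}$ and $|\det DY(0)|\ge d/2$.

If $\det DY(0)$ were negative, the trace of $DF(0)$ would be at least $2+a^2d/2-2\lambda^{A_1}>2$. The only fixed point of $F$ would have index $-1$, against the Lefschetz formula. Hence $D^2G$ is definite on the disc $|w|\le\mu^{1/5}$, with eigenvalues of modulus at least $\mu^{1/5}$. On the boundary of this disc, $|G|\ge\mu^{3/5}/2$, whereas $|G(z)|\le K^C\mu$. So the orbit of $z$ is a convex curve around the origin inside this disc, and~\eqref{eq:Central} holds. The punctured region inside the orbit is also filled by convex closed orbits.

\medskip\noindent
\emph{Step 4: The global phase portrait.} The orbit $\gamma_0$ is not central, by~\eqref{eq:Gamma0}. So $|Y|>\mu$ on it. Consider the maximal family of nested closed orbits in the interior of $\D$ that contains $\gamma_0$ and on which $|Y|>\mu$. It is parametrized by an interval of values of $G$, whose length is at most $2$. By~\eqref{eq:NoTwist}, all its periods are at most $K^{C_0}$.

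The annuli of Lemma~\ref{lem:Annulus} have a uniform size along the family. Hence the family converges at each end to a closed orbit on which $|Y|\ge\mu$. This orbit either is $\partial\D$ or contains a point where $|Y|=\mu$. In the second case it is central. The outer end encloses $\gamma_0$, so it is not central, by~\eqref{eq:Gamma0} and~\eqref{eq:Central}. It is therefore $\partial\D$. The inner end is not $\partial\D$, so it is central. We conclude that $\D\setminus\{0\}$ is a union of closed orbits around the origin, and that $|Y(z)|\ge\mu|z|$ on $\D$.

\medskip\noindent
\emph{Step 5: The conjugacy.} Lemma~\ref{lem:ActionAngle} applies to $G$ or to $-G$, with $1/\mu$ in place of $K$. It gives a $K^C$-tame conjugacy $H$ that turns $\phi_Y^a$ into the map $z\mapsto R_{\pm a/T(H(z))}z$. The period $T$ is $K^C$-tame and at least $K^{-C}$. Outside a disc of radius $K^C\lambda$, all orbits satisfy $|Y|\ge\lambda$. So~\eqref{eq:NoTwist} shows that the oscillation of $T$ on $\D$ is at most $K^C\lambda$. Therefore $H^{-1}FH$ is $K^C\lambda$-close to a rigid rotation, and the lemma follows from~\eqref{eq:Boundary}. \qed

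\subsection{Proof of Theorem~\ref{thm:Technical}}\label{ssec:Technical}

The constant $A$ is chosen last. By~\eqref{eq:Boundary}, $4b\le\eps+\eta$, so $b\le\eps$. Hence
\begin{equation}\label{eq:Hierarchy}
M|\log b|\le M|\log\eta|\le\eps^{-1/A}\le b^{-1/A},\qquad b^{-1}\le\eta^{-1/A}.
\end{equation}

\medskip\noindent
\emph{Step 1: Averaging.} We apply Lemma~\ref{lem:Averaging} to $\tilde F$, with $s=1/M$. By~\eqref{eq:Hierarchy}, the remainder is much smaller than $\eta/M$. So the vector field $X$ satisfies
\[
|X|_{3s/4}\le2\eps,\qquad \|\phi_X^1-F\|_1\le2\eta.
\]

\medskip\noindent
\emph{Step 2: The field is almost Hamiltonian.} We show that $\operatorname{div}X$ on $\D$, the normal component of $X$ on $\partial\D$, and $X(0)$ are all $O(\eta)$.

Let $u=\operatorname{div}X$ and $\tau=\max\{\|u\|_0,\eta\}$. Since $F$ preserves the area,
\[
\int_0^1u\circ\phi_X^t\,dt=\log\det D\phi_X^1=O(\eta)\quad\mbox{on $\D$}.
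\]
Lemma~\ref{lem:TwoConstants} and the Cauchy estimates give $|\nabla u|\le C\tau M\log^2\eta$ on $D_{3\eps}$. Thus $|u\circ\phi_X^t-u|\le\tau/2$ on $\D$ for $0\le t\le1$. It follows that $\tau\le C\eta$.

Now let $v(z)=\langle X(z),z\rangle$ and $\tau=\max\{\sup_{\partial\D}|v|,\eta\}$. By the three-lines theorem in the angular variable, the tangential derivative of $v$ on $\partial\D$ is at most $C\tau M|\log\eta|$. Also, $|\nabla v|\le CM\eps$ near $\D$. Let $z(t)$, $0\le t\le1$, be an orbit starting on $\partial\D$. We have $\frac{d}{dt}|z|^2=2v(z)$, so Gronwall's inequality gives $\big||z(t)|-1\big|\le C\tau$. Hence $|v(z(t))-v(z(0))|\le\tau/2$. On the other hand, $\int_0^1v(z(t))\,dt=O(\eta)$, because $F$ preserves $\partial\D$. Again $\tau\le C\eta$.

Finally, $|X(\phi_X^t(0))-X(0)|\le|X(0)|/2$ for $0\le t\le1$, and $|\phi_X^1(0)|\le2\eta$. So $|X(0)|\le4\eta$.

\medskip\noindent
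\emph{Step 3: Correction of the field.} Define
\[
G_0(z)=\int_0^1\langle X(tz)-X(0),z^\perp\rangle\,dt.
\]
The homotopy formula gives
\[
X(z)-(\nabla G_0)^\perp(z)=X(0)+z\int_0^1t\,u(tz)\,dt.
\]
This difference is $O(\eta)$ on $\D$ and $O(\eta^{3/4})$ on $D_{c/M}$. In particular, the tangential derivative of $G_0$ on $\partial\D$ is $O(\eta)$. So the non-constant Fourier coefficients of $G_0|_{\partial\D}$ are bounded by $C\min\{\eta,e^{-c|l|/M}\}$.

Let $w$ be the harmonic function whose boundary values are those of $G_0$ minus their mean. Its expansion in powers of $z_1\pm iz_2$ shows that $|w|_{c/M}\le CM\eta^{3/4}$, for a smaller $c$. The function $G_1=G_0-(z_1^2+z_2^2)w$ is constant on $\partial\D$ and has a critical point at the origin. Its vector field $X_1$ is $M^C\eta^{3/4}$-close to $X$ on $D_{c/M}$. Therefore
\[
\|\phi^1_{X_1}-F\|_1\le\eta^{1/2}.
\]

\medskip\noindent
\emph{Step 4: Application of the isochrony lemma.} Let $a=\|X_1\|_0$. By~\eqref{eq:Boundary}, we have $b\le a\le3\eps$. Lemma~\ref{lem:TwoConstants} gives $|X_1|\le ea$ on $D_{c/(M\log^2b)}$. Hence $G=G_1/a$ is $K$-tame, with $K=(M|\log b|)^C$. Set $\lambda=\eta^{1/(2A_1)}$. If $A$ is large, then~\eqref{eq:Hierarchy} implies that $\lambda\le a\le K^{-A_1}$. By Lemma~\ref{lem:Isochrony}, $F$ is $(K^C,K^C\lambda)$-reducible. For large $A$ we also have $K^C\le(M|\log b|)^A$ and $K^C\lambda\le\eta^{1/A}$. \qed

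\subsection{Proof of Theorem~\ref{thm:Remainder}}

We apply Theorem~\ref{thm:Technical} to the pseudo-rotation $F=g^q$. The constant $\kappa_*$ is taken small in terms of $A$.

\medskip\noindent
\emph{The analytic case.} Lemma~\ref{lem:Displacement} gives $\|F-\Id\|_0\le M^Cb^{1/2}$. Then Lemma~\ref{lem:TwoConstants} gives $|F-\Id|_{c/M}\le b^{1/4}$. The hypotheses of Theorem~\ref{thm:Technical} hold with $M/c$ in place of $M$ and
\[
\tilde F=F,\qquad \eps=b^{1/4},\qquad \eta=\exp\big(-b^{-1/(8A)}\big).
\]
Let $H$ be the resulting conjugacy, and let $\hat g=H^{-1}gH$. Both are $(M|\log b|)^C$-tame. So $\|D\hat g\|_0\le1/b$, and~\eqref{eq:Tail} gives $\mathcal T_b(\hat g)\le\exp(-b^{-1/2})$. Lemma~\ref{lem:Root}, with $\tau=\eta^{1/A}$, proves~(i).

\medskip\noindent
\emph{The smooth case.} Let $P=b^{-\kappa}$ and $M=P^2$. We first choose $r$ large in terms of $\kappa$ and $J$, and then $b_*$ small. Lemma~\ref{lem:Displacement} gives $\|F-\Id\|_0\le CPb^{1/2}$. Let $\tilde F=\Id+S_{1/M}(F-\Id)$. By~\eqref{eq:Smoothing},
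\[
|\tilde F-\Id|_{1/M}\le b^{1/3}=:\eps,\qquad \|F-\tilde F\|_1\le C_rP^{2-r}/b\le P^{-r/2}=:\eta.
\]
Here $M|\log\eta|\le P^3$ and $\eta\le b^A$, so Theorem~\ref{thm:Technical} applies. It gives a $P^{3A}$-tame conjugacy $H$ such that $\hat g=H^{-1}gH$ satisfies $\|\hat g^q-R_{q\alpha}\|_0\le\eta^{1/A}$. By~\eqref{eq:Interpolation} and~\eqref{eq:Tail},
\[
\|D\hat g\|_0\le P^C\le1/b,\qquad \|\hat g\|_r\le C_rP^{Cr}/b,\qquad \mathcal T_b(\hat g)\le b^{r/2}.
\]
For large $r$, both $\eta^{1/A}$ and $b^{r/2}$ are at most $\tau=b^{40J}$. Lemma~\ref{lem:Root} proves~(ii). \qed

\section{Proof of Theorem~\ref{thm:Growth}}\label{sec:ProofGrowth}

\subsection{Two technical lemmas}

\begin{lem}\label{lem:Iterates}
Let $u$ be a smooth diffeomorphism of $\D$, and let $R$ be a rotation. If $m\ge1$ and $m\|u-R\|_1\le1$, then $\|u^m\|_1\le e$ and $\|u^m\|_r\le C_r(1+m\|u-R\|_r)$ for all $r\ge1$.
\end{lem}

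\begin{proof}
Let $v=u-R$. Clearly $\|Du^i\|_0\le(1+1/m)^i\le e$ for $i\le m$. Fix $r\ge2$ and put $x_i=1+\|D^ru^i\|_0$. By the chain rule, $D^r(u\circ u^i)$ is the sum of $Du\cdot D^ru^i$ and of terms that contain one factor $D^jv$, with $2\le j\le r$, and $j$ derivatives of $u^i$ of total order $r$. Let $t=(j-1)/(r-1)$. Interpolating between $C^1$ and $C^r$, we bound such a term by
\[
C_r\big(\|v\|_1x_i\big)^{1-t}\|v\|_r^t\le C_r\big(\|v\|_1x_i+\|v\|_r\big).
\]
Hence $x_{i+1}\le(1+C_r/m)x_i+C_r\|v\|_r$ for $i<m$, and the lemma follows.
\end{proof}

Given $0<\eps<1$, Dirichlet's theorem provides an integer $q$ such that
\begin{equation}\label{eq:Dirichlet}
1\le q\le\eps^{-1/4},\qquad b:=\dz{q\alpha}\le\eps^{1/4}.
\end{equation}
No lower bound on $b$ will be needed. This is why the results are uniform in $\alpha$.

\begin{lem}[Iterative lemma]\label{lem:Iterative}
There are absolute constants $\kappa_0>0$ and $B\ge8$ with the following property. Let $0<\kappa\le\kappa_0$, $J\ge1$, and $K\ge1$. There exist $r=r(\kappa,J)$ and $\eps_0=\eps_0(\kappa,J,K)>0$ such that, if $\|f\|_r\le K$ and $f$ is $(\eps^{-\kappa},\eps)$-reducible with $\eps\le\eps_0$, then $f$ is $(b^{-B\kappa},b^J)$-reducible for any $b$ as in~\eqref{eq:Dirichlet}.
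\end{lem}

\begin{proof}
Let $M=\eps^{-\kappa}\le b^{-4\kappa}$, and let $g=H^{-1}fH$ be the given conjugate. Fix any $r\ge2$, and take $\eps$ small in terms of $r$, $\kappa$, and $\|f\|_r$. Then~\eqref{eq:Interpolation} gives $\|g\|_j\le M^{Cj}$ for $1\le j\le r$. It also gives $\|g-R_\alpha\|_1\le M^C\eps^{1/2}\le\eps^{1/4}$, if $\kappa_0$ is small. By Lemma~\ref{lem:Iterates}, $\|g^q\|_1\le e$ and $\|g^q\|_r\le qM^{Cr}$.

Since $q\le1/b$, the hypotheses of Theorem~\ref{thm:Remainder}(ii) hold for $g$ with $C\kappa$ in place of $\kappa$. This constant $C$ does not depend on $r$. We require $C\kappa_0\le\kappa_*$, and take the order $r$ given by that theorem. Then $g$ is $(b^{-C\kappa},b^J)$-reducible. We compose the resulting conjugacy with $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Growth}}

\noindent
\emph{Step 1: Starting the iteration.} We show that $f$ is $(\eps^{-\kappa_0},\eps)$-reducible for arbitrarily small values of $\eps$.

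For any $\kappa\le\kappa_0$, Lemma~\ref{lem:Iterative} with $J=B$ shows that $(\eps^{-\kappa},\eps)$-reducibility is preserved under the replacement
\begin{equation}\label{eq:Replacement}
\eps\longmapsto b^B\le\eps^2.
\end{equation}
So this replacement can be repeated indefinitely once $\eps\le\eps_0$.

Assume~(a), and let $k\ge r(\kappa_0,B)$. By~\eqref{eq:Boundary}, the identity shows that $f$ is $(2,2\eps_*(K))$-reducible. We choose $\eps_*(K)$ so that $\eps=2\eps_*(K)$ satisfies $\eps\le\eps_0(\kappa_0,B,K)$ and $\eps^{-\kappa_0}\ge2$. Then we iterate~\eqref{eq:Replacement}.

Assume~(b), and let $m$ be one of the integers in that condition. There is $q\le m$ with $b=\dz{q\alpha}\le1/m$. Both $\|f\|_k$ and $\|f^q\|_k$ are at most $b^{-\kappa_*}$. We apply Theorem~\ref{thm:Remainder}(ii) with $\kappa=\kappa_*$ and an absolute $J\ge C\kappa_*/\kappa_0$. This gives the claim with $\eps=b^J$, provided that $k$ is at least the corresponding order $r$. These two requirements fix $k$.

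\medskip\noindent
\emph{Step 2: Lowering the exponent.} Let $0<\kappa\le\kappa_0$. Since $f$ is $C^\infty$, we can apply Lemma~\ref{lem:Iterative} with exponent $\kappa_0$ and $J=B\kappa_0/\kappa$ to all the small values of $\eps$ found in Step~1. We obtain that $f$ is $(\eps^{-\kappa},\eps)$-reducible for arbitrarily small values of $\eps$. This is the last assertion of the theorem.

\medskip\noindent
\emph{Step 3: Bounds for all the iterates.} Fix $r\ge1$, and let $\kappa$ be small in terms of $r$. Step~2 and~\eqref{eq:Replacement} give a sequence $\eps_{j+1}=b_j^B$ and $\eps_j^{-\kappa}$-tame conjugacies $H_j$ such that $g_j=H_j^{-1}fH_j$ satisfies $\|g_j-R_\alpha\|_0\le\eps_j$. Here $b_j$ and an integer $q=q(j)$ are associated with $\eps_j$ by~\eqref{eq:Dirichlet}. The sequence $b_j$ decreases to zero.

We have $\|g_j\|_{4r}=O(\eps_j^{-C\kappa r})$. So interpolation gives $\|g_j-R_\alpha\|_{2r}\le\eps_j^{1/4}$ for large $j$. By Lemma~\ref{lem:Iterates},
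\[
\|g_j^i\|_{2r}\le C_r,\qquad 0\le i\le q.
\]
Lemma~\ref{lem:Displacement} and interpolation now give $\|g_j^q-\Id\|_r\le C_rb_j^{1/4}$. A second application of Lemma~\ref{lem:Iterates}, with $u=g_j^q$ and $R=\Id$, shows that $\|g_j^{lq}\|_r\le C_r$ for $l\le b_j^{-1/5}$. Writing $m=lq+i$, we conclude that $\|g_j^m\|_r\le C_r$ for all $m\le b_j^{-1/5}$.

Given a large $m$, choose $j$ with $b_{j-1}^{-1/5}<m\le b_j^{-1/5}$. Then $\eps_j^{-1}=b_{j-1}^{-B}\le m^{5B}$, and so
\[
\|f^m\|_r=\|H_jg_j^mH_j^{-1}\|_r\le C_r\eps_j^{-C\kappa r}\le C_rm^{5BC\kappa r}.
\]
As $\kappa$ can be taken arbitrarily small, $f$ is slow. \qed

\end{document}
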